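# Global weak solutions for incompressible polymeric fluids with memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the incompressible Navier–Stokes equations in two and three dimensions, coupled to an extra stress that is a nonlinear, nonlocal-in-time functional of the velocity gradient seen by each fluid particle. No spatial diffusion acts on this stress. We prove that global-in-time weak solutions exist for all finite-energy data, under hypotheses that concern a single particle: linear growth, a lower bound on the work, and local stability. The theorem applies to finitely extensible bead-spring chains with subdiffusive memory and full drag, to a time-fractional model of rods, and to K-BKZ fluids with a bounded strain measure, including the integral Doi–Edwards model and fractional K-BKZ models. The key step is a compactness lemma for causal functionals, which replaces the model-specific defect measures of earlier work. We also prove weak-strong uniqueness without a smallness condition.

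## 1 Introduction

The stress in a polymeric liquid depends on the past deformation of the material. Kinetic theory describes this dependence by a Fokker–Planck equation for the molecular configurations [3, 11], and continuum rheology describes it by integrals over the deformation history [3, 21]. In both cases the stress at a fluid particle is a functional of the velocity gradient along the path of that particle. A basic question is for which functionals Leray's existence theorem remains true.

Models with power-law memory have received much recent attention [15]. Fritz, Süli and Wohlmuth proved the existence of weak solutions to a time-fractional dumbbell model with corotational drag [13], and then to a bead-spring chain model with full drag and a general singular kernel [14]. Their uniqueness theorem in [14] requires two regular solutions and a small conformation space. As in the local theory of Barrett and Süli [2], compactness in space comes from centre-of-mass diffusion. This term is very small in practice, and it is absent from the classical models.

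Without such diffusion, existence has been proved one model at a time. Lions and Masmoudi treated corotational models and rigid rods [17, 18]. Masmoudi treated FENE dumbbells [20] and several rate-type models [19]; see also [5]. These proofs use an evolution equation for a defect measure adapted to the model. For nonlinear integral laws, Chupin obtained global strong solutions in two dimensions [6, 7]. Zvyagin and Orlov [25] used regular Lagrangian flows for a fractional law that is linear in the strain rate. We know of no three-dimensional large-data result for the K-BKZ or Doi–Edwards laws, or for kinetic models with memory and without centre-of-mass diffusion.

We prove one existence theorem for a general class of stress functionals. It covers the models just named, in the forms given in Section 2.2. It also recovers the theorem of [20] on bounded domains, for all data of finite entropy and bounded polymer density. The memory is always recorded along particle paths, so the system of [14], whose memory is recorded at a fixed point in space, is not a special case.

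Two ideas come from [17, 20]: the splitting of the velocity by Stokes problems, which gives a local energy inequality for oscillations, and the propagation of compactness along the DiPerna–Lions flow. The new ingredient is a Gårding inequality around the limiting history of each particle. It follows from local stability for moderate perturbations and from the work inequality for large ones. A stopping-time argument then excludes oscillations, however badly the constant in this inequality depends on the particle.

Section 2 introduces the models and tools and ends with the compactness lemma. Section 3 states and proves the main results, Theorems 1, 2 and 3. Section 4 describes what remains open.

## 2 Preliminaries

### 2.1 Definitions

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain. Let $T>0$ be arbitrary, $\Omega_T:=(0,T)\times\Omega$, and let $\nu>0$ be the solvent viscosity.

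A *history* is an element of the space $\mathcal K$ of $L^2(0,T)$ functions with values in the trace-free $d\times d$ matrices. We write $|\kappa|_{p,t}:=\|\kappa\|_{L^p(0,t)}$, $|\kappa|_p:=|\kappa|_{p,T}$ and $\mathcal K_R:=\{\kappa\in\mathcal K:|\kappa|_2\le R\}$.

**Definition 1.** Let $\mathcal T_a:\mathcal K\to L^2(0,T;\mathbb R^{d\times d})$, $a\in\Omega$, be such that $a\mapsto\mathcal T_a\kappa$ is measurable for every $\kappa$. We call this family *admissible* if there are $\theta\in[0,\nu)$, $C_0>0$ and $0\le c\in L^2(\Omega)$ such that the following hold for almost every $a$, all $t\in[0,T]$ and all $\kappa,\kappa'\in\mathcal K$.

- **(H1) Causality.** If $\kappa=\kappa'$ on $(0,t)$, then $\mathcal T_a\kappa=\mathcal T_a\kappa'$ on $(0,t)$.
- **(H2) Growth.** $|\mathcal T_a\kappa|_2\le c(a)+C_0|\kappa|_2$.
- **(H3) Work inequality.** $\int_0^t\kappa:\mathcal T_a\kappa\,ds\ge-c(a)^2-\theta|\kappa|_{2,t}^2$.
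- **(H4) Continuity.** On each $\mathcal K_R$, the map $\mathcal T_a$ is uniformly continuous from the $L^1$ norm to the $L^1$ norm.
- **(H5) Local stability.** For each $R$ there is a finite $\Lambda=\Lambda(a,\kappa,R)$ such that
$$\int_0^t\xi:\big(\mathcal T_a(\kappa+\xi)-\mathcal T_a\kappa\big)\,ds\ge-\theta|\xi|_{2,t}^2-\Lambda|\xi|_{1,t}^2\qquad\forall\,\xi\in\mathcal K_R .$$

The label $a$ is the initial position of a particle and encodes its initial microstructure. Hypothesis (H3) holds with $\theta=0$ whenever the model has a nonnegative free energy. Nothing is assumed about the size of $\Lambda$.

A convenient sufficient condition for the last two hypotheses is this: for all $R,\varepsilon>0$ there is $C=C(a,R,\varepsilon)$ with
$$|\mathcal T_a\kappa'-\mathcal T_a\kappa|_2\le\varepsilon|\kappa'-\kappa|_2+C|\kappa'-\kappa|_1\qquad\forall\,\kappa,\kappa'\in\mathcal K_R.\tag{L}$$
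Indeed, (L) implies (H4). Applied with $\kappa'=\kappa+1_{(0,t)}\xi$, together with (H1), it gives (H5) for every $\theta>0$.

### 2.2 Modelling

With the convention $(\nabla u)_{ij}=\partial_ju_i$, we study
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p-\nu\Delta u-\operatorname{div}\mathbb S=f,\qquad\operatorname{div}u=0\quad\text{in }\Omega_T,\tag{1}$$
with $u=0$ on $\partial\Omega$ and $u(0)=u_0$. If $X$ is the flow of $u$, the constitutive law is
$$\mathbb S(t,X(t,a))=(\mathcal T_a\kappa_a)(t),\qquad\kappa_a(t):=\nabla u(t,X(t,a)).\tag{2}$$
We have three classes of examples in mind.

**(A) Bead-spring chains with subdiffusive memory.** Let $D\subset\mathbb R^{dK}$ be a bounded open set of conformations $q=(q^1,\dots,q^K)$. Let $M\in C^1(D)$ be a positive Maxwellian with integral one, and let $\mathbb A\in L^\infty(D;\mathbb R^{dK\times dK})$ be symmetric and uniformly positive definite. Let $\beta>0$, and let $k\in L^1(0,T)$ be nonnegative and nonincreasing.

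We write $y(t,q)$ for the scaled density $\widehat\psi=\psi/M$ along the path of $a$, and $\kappa q:=(\kappa q^1,\dots,\kappa q^K)$. The density solves
$$M\,\partial_t\big(\beta y+k*[y-y_0]\big)+\operatorname{div}_q(My\,\kappa q)=\operatorname{div}_q(M\mathbb A\nabla_qy),\qquad y(0)=y_0:=\widehat\psi_0(a,\cdot),\tag{3}$$
with no flux through $\partial D$. The stress is the Kramers expression, in the form used in [14]:
$$\mathcal T_a\kappa:=\mathbb S(y):=\sum_{j=1}^K\int_DM\,\nabla_{q^j}y\otimes q^j\,dq.\tag{4}$$

The case $k=0$, $\beta=1$ includes the classical FENE chain. The choice $k(t)=t^{-\alpha}/\Gamma(1-\alpha)$, $0<\alpha<1$, gives the operator $\beta\partial_t+\partial_t^\alpha$ of mobile–immobile models with power-law trapping [10, 22]. Equation (3) differs from the equation in [14] in three ways: the memory follows the particle, there is no centre-of-mass diffusion, and the first-order term is retained. No convexity, product structure or boundary behaviour of $M$ is required.

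**(B) Subdiffusive rods.** Let $(k,\tilde k)$ be a $\mathcal{PC}$ pair, meaning that $k$ is as above and $k*\tilde k=1$. Suppose that $\tilde k\in L^2(0,T)$; for the Caputo derivative this means $\alpha>1/2$. On the unit sphere put $b_\kappa(n):=\kappa n-(\kappa:n\otimes n)n$. With $\gamma\ge0$, the model is
$$\partial_t(k*[\psi-\psi_0])+\operatorname{div}_n(b_\kappa\psi)=\Delta_n\psi,\tag{5}$$
$$\mathcal T_a\kappa:=\int_{S^{d-1}}\big[d\,n\otimes n-\mathbb I+\gamma(\kappa:n\otimes n)\,n\otimes n\big]\psi\,dn.\tag{6}$$

**(C) K-BKZ fluids.** Let $\partial_t\Phi(t,t')=\kappa(t)\Phi(t,t')$ with $\Phi(t',t')=\mathbb I$. Let the measurable map $F_0:\Omega\times(0,\infty)\to SL(d)$ describe the deformation before time zero. Put $F_s(t):=\Phi(t,t-s)$ for $s\le t$ and $F_s(t):=\Phi(t,0)F_0(a,s-t)$ for $s>t$. The stress is
$$(\mathcal T_a\kappa)(t):=\int_0^\infty m(s)\,\mathbb G(F_s(t))\,ds,\qquad\text{where }\int_0^\infty|m(s)|\min\{s,1\}\,ds<\infty.\tag{7}$$
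The strain measure $\mathbb G\in C^1(SL(d);\mathbb R^{d\times d})$ satisfies
$$\mathbb G(\mathbb I)=0,\qquad|\mathbb G(F)|\le C,\qquad|D\mathbb G(F)[AF]|\le C|A|\quad\text{for all trace-free }A.\tag{8}$$

These conditions hold for the Doi–Edwards tensor $\langle Fn\otimes Fn/|Fn|^2\rangle-\mathbb I/d$, where the brackets denote the average over $n\in S^{d-1}$. They also hold for the damped Finger tensor $(FF^{\mathsf T}-\mathbb I)/(1+\lambda(|F|^2-d))$, $\lambda>0$. The kernel $m$ may behave like $s^{-1-\alpha}$ at the origin, as in fractional K-BKZ models [15].

### 2.3 Function spaces and flows

Let $H$ and $V$ be the closures of the solenoidal fields in $C_c^\infty(\Omega)^d$ in $L^2$ and in $W^{1,2}$, respectively. Their elements are extended by zero. The $L^2$ norm in space is denoted by $\|\cdot\|$. Fix an open ball $B$ containing the closed $1$-neighbourhood of $\Omega$, and put $Q:=(0,T)\times B$. For $a\in B\setminus\Omega$ we set $\mathcal T_a:=0$ and $c(a):=0$.

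We use the following facts from the DiPerna–Lions theory [9, 1]. Let $b\in L^2(0,T;W^{1,2}_0(B)^d)$ be solenoidal.

- There is an essentially unique map $X$ such that $X(t,a)=a+\int_0^tb(s,X(s,a))\,ds$ for almost every $a$, and each $X(t,\cdot)$ preserves Lebesgue measure. Each $X(t,\cdot)$ is essentially bijective.
- If $b\in L^2(0,T;V)$, then $X(t,\cdot)$ preserves $\Omega$.
- If $b^n$ is a bounded sequence of such fields and $b^n\to b$ in $L^1(Q)$, then $X^n\to X$ in measure.

Consequently $(\mathsf Cg)(t,a):=g(t,X(t,a))$ defines a surjective isometry of every $L^p(Q)$. In the situation of the last item,
$$\mathsf C_ng\to\mathsf Cg\quad\text{and}\quad\mathsf C_n^{-1}g\to\mathsf C^{-1}g\quad\text{in }L^p(Q),\qquad g\in L^p(Q),\ p<\infty.\tag{9}$$
The first convergence follows by density of continuous functions. The second follows from $\|\mathsf C_n^{-1}g-\mathsf C^{-1}g\|_{L^p}=\|g-\mathsf C_n\mathsf C^{-1}g\|_{L^p}$.

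For sequences bounded in $L^2(Q)$ we write $g^n\simeq\tilde g^n$ if $g^n-\tilde g^n\to0$ in $L^1(Q)$, and hence in $L^r(Q)$ for all $r<2$. We call $(g^n)$ *2-equi-integrable* if $(|g^n|^2)$ is equi-integrable. Two standard facts are needed.

- **(E1)** Every bounded sequence in $L^2(Q)$ has a subsequence with $g^n\simeq\tilde g^n$, where $(\tilde g^n)$ is 2-equi-integrable. It is obtained by truncation at slowly diverging levels [12].
- **(E2)** If $(g^n)$ is 2-equi-integrable and $(h^n)$ is bounded in $L^2(Q)$, then $(g^nh^n)$ is equi-integrable. If in addition $h^n\simeq0$, then $g^nh^n\to0$ in $L^1(Q)$.

### 2.4 Nonlocal derivative

Let $H_M:=L^2_M(D)$, with inner product $(\cdot,\cdot)_M$. Let $V_M:=W^{1,2}_M(D)$ and $\mathcal W:=L^2(0,T;V_M)\cap W^{1,2}(0,T;V_M^*)$. For $y\in\mathcal W$ we have $\partial_t(k*[y-y(0)])=k*\partial_ty$. The weak form of (3), with a source $g$, is
$$\langle\beta\partial_ty+k*\partial_ty,\zeta\rangle+(\mathbb A\nabla_qy-y\,\kappa q,\nabla_q\zeta)_M=\langle g,\zeta\rangle\qquad\forall\,\zeta\in V_M.\tag{10}$$
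Part (i) of the next lemma is a form of the convexity inequality in [16].

**Lemma 1.** (i) *Let $y\in\mathcal W^N$ take values in a closed convex subset of $\mathbb R^N$ on which $G\ge0$ is convex with Lipschitz gradient. Put $\mathcal G(t):=\int_DMG(y(t))\,dq$. Then*
$$\int_0^t\langle\beta\partial_ty+k*\partial_ty,\nabla G(y)\rangle\,ds\ge\beta\mathcal G(t)+(k*\mathcal G)(t)-(\beta+|k|_{1,t})\,\mathcal G(0).\tag{11}$$

(ii) *For $\kappa\in\mathcal K_R$, $y_0\in H_M$ and $g\in L^2(0,T;V_M^*)$, problem (10) has a unique solution $y\in\mathcal W$ with $y(0)=y_0$, and*
$$\|y\|_{\mathcal W}\le C_R\big(\|y_0\|_{H_M}+\|g\|_{L^2(0,T;V_M^*)}\big).$$
*If $g=0$, the mass $\int_DMy\,dq$ is conserved, and $y_0\ge0$ implies $y\ge0$.*

*Proof.* (i) The term with $\beta$ is given by the chain rule. If $k$ is bounded and $\mu:=-dk\ge0$, then
$$(k*\partial_ty)(t)=k(t)\,[y(t)-y(0)]+\int_{(0,t]}[y(t)-y(t-s)]\,\mu(ds).$$
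Convexity gives $\langle k*\partial_ty,\nabla G(y)\rangle\ge\partial_t(k*[\mathcal G-\mathcal G(0)])$, and we integrate in time. For general $k$, apply this to $\min\{k,j\}$ with the same $y$ and let $j\to\infty$.

(ii) The Galerkin approximations solve linear Volterra equations. Use (11) with $G(y)=y^2/2$, together with
$$|(y\,\kappa q,\nabla_qy)_M|\le\tfrac12(\mathbb A\nabla_qy,\nabla_qy)_M+C|\kappa(t)|^2\|y\|_{H_M}^2 .$$
Gronwall's lemma gives a bound in $L^\infty(0,T;H_M)\cap L^2(0,T;V_M)$, and it also gives uniqueness. The Volterra operator $z\mapsto\beta z+k*z$ is invertible on $L^2(0,T;V_M^*)$. The equation therefore bounds the time derivative of the limit, and the choice $\zeta=1$ gives conservation of mass. The energy estimate with $G(y)=\min\{y,0\}^2/2$ gives nonnegativity. ∎

For model (B) we use Alikhanov's inequality, convolved with $\tilde k$ (see [24] and [14, Section 2.4]). If $Z$ is a Hilbert space, $z\in L^2(0,T;Z)$, and $k*z\in W^{1,2}(0,T;Z)$ vanishes at $t=0$, then
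$$\tfrac12\|z\|_Z^2\le\tilde k*\big(\partial_t(k*z),z\big)_Z\qquad\text{almost everywhere}.\tag{12}$$

### 2.5 A compactness lemma for functionals with memory

In this subsection $(\mathcal T_a)$ is admissible and $\theta':=(\theta+\nu)/2$. For a trace-free $\kappa\in L^2(Q)$ we put $(\mathcal T\kappa)(\cdot,a):=\mathcal T_a(\kappa(\cdot,a))$. This function is measurable by (H4), and it belongs to $L^2(Q)$ by (H2).

**Lemma 2.** *If $\kappa^n\simeq\tilde\kappa^n$, then $\mathcal T\kappa^n\simeq\mathcal T\tilde\kappa^n$.*

*Proof.* Let $\omega_a(R,\delta)$ be the supremum of $|\mathcal T_a\kappa-\mathcal T_a\tilde\kappa|_1$ over all histories with $|\kappa|_2,|\tilde\kappa|_2<R$ and $|\kappa-\tilde\kappa|_1<\delta$. It suffices to take the supremum over a countable dense set, so $\omega_a$ is measurable in $a$. By (H2), (H4) and dominated convergence, $\int_B\omega_a(R,\delta)\,da\to0$ as $\delta\to0$.

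The labels at which $(\kappa^n,\tilde\kappa^n)$ violates one of the three constraints have measure at most $CR^{-2}+o(1)$. By (H2) and the Cauchy–Schwarz inequality,
$$\limsup_{n\to\infty}\|\mathcal T\kappa^n-\mathcal T\tilde\kappa^n\|_{L^1(Q)}\le\int_B\omega_a(R,\delta)\,da+C/R.$$
Let $\delta\to0$ and then $R\to\infty$. ∎

Next we remove the restriction on the size of $\xi$ in (H5).

**Lemma 3** (Gårding inequality). *Let $\kappa\in L^2(Q)$ be trace-free, and write $\kappa_a:=\kappa(\cdot,a)$. There is a measurable, almost everywhere finite function $\Lambda\ge0$ on $B$ such that*
$$\int_0^t\xi:\big(\mathcal T_a(\kappa_a+\xi)-\mathcal T_a\kappa_a\big)\,ds\ge-\theta'|\xi|_{2,t}^2-\Lambda(a)|\xi|_{1,t}^2\qquad\forall\,\xi\in\mathcal K,\ t\in[0,T].\tag{13}$$

*Proof.* By (H1) we may assume that $\xi=0$ on $(t,T)$. With $\kappa':=\kappa_a+\xi$, the left-hand side equals
$$\int_0^t\kappa':\mathcal T_a\kappa'\,ds-\int_0^t\kappa_a:\mathcal T_a\kappa'\,ds-\int_0^t\xi:\mathcal T_a\kappa_a\,ds .$$
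By (H3) and (H2) this is at least $-\theta|\xi|_2^2-C(1+|\xi|_2)$, where $C$ depends only on $\theta$, $C_0$, $c(a)$ and $|\kappa_a|_2$. It is therefore at least $-\theta'|\xi|_2^2$ once $|\xi|_2\ge R_0(a)$. For $|\xi|_2\le R_0(a)$ we use (H5).

By (H2) and (H4), $\mathcal T_a$ is continuous from $L^2$ to weak $L^2$. Both sides of (13) are thus continuous in $(\xi,t)$, and the least possible $\Lambda(a)$ is a countable supremum of measurable functions. ∎

**Lemma 4** (Compactness). *Let $\kappa^n,\kappa,\xi^n\in L^2(Q)$ be trace-free, with $\kappa^n\simeq\kappa+\xi^n$. Suppose that $(\xi^n)$ is 2-equi-integrable, that $\xi^n\rightharpoonup0$ in $L^2(Q)$, and that*
$$\limsup_{n\to\infty}\int_E\big(\nu|\xi^n|^2+\xi^n:\mathcal T\kappa^n\big)\le0\qquad\text{for every measurable }E\subset Q.\tag{14}$$
*Then $\kappa^n\to\kappa$ and $\mathcal T\kappa^n\to\mathcal T\kappa$ in $L^1(Q)$.*

*Proof.* It suffices to argue along a subsequence for which $|\xi^n|^2\rightharpoonup\sigma\ge0$ weakly in $L^1(Q)$. With $\Lambda$ from Lemma 3, define the measurable functions
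$$t_0(a):=\max\Big\{t\in[0,T]:\int_0^t\sigma(s,a)\,ds=0\Big\},\qquad t_1(a):=\min\Big\{T,\ t_0(a)+\frac{\nu-\theta'}{2(1+\Lambda(a))}\Big\}.$$
Put $E:=\{t_0(a)<t<t_1(a)\}$, $E_1:=\{t<t_1(a)\}$ and $\eta^n:=1_E\xi^n$.

By the choice of $t_0$, we have $\xi^n\to0$ in $L^2$ on $\{t<t_0(a)\}$. Hence $1_{E_1}\kappa^n\simeq1_{E_1}(\kappa+\eta^n)$. Lemma 2 and (H1) give
$$1_{E_1}\mathcal T\kappa^n\simeq1_{E_1}\mathcal T(\kappa+\eta^n).$$
By (E2) we may replace $\mathcal T\kappa^n$ in (14), for this set $E$, by $\mathcal T(\kappa+\eta^n)$. Since $\xi^n\rightharpoonup0$, we may also subtract $\mathcal T\kappa$. Thus
$$\limsup_{n\to\infty}\int_B\int_0^{t_1(a)}\Big(\nu|\eta^n|^2+\eta^n:\big(\mathcal T(\kappa+\eta^n)-\mathcal T\kappa\big)\Big)\,dt\,da\le0 .$$

For each label, the Cauchy–Schwarz inequality and the choice of $t_1$ give
$$\Lambda|\eta^n|_1^2\le\Lambda\,(t_1-t_0)\,|\eta^n|_2^2\le\tfrac12(\nu-\theta')|\eta^n|_2^2 .$$
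By (13), the inner integral above is at least $\frac12(\nu-\theta')|\eta^n(\cdot,a)|_2^2$. It follows that $\int_E\sigma=0$, so $\int_0^{t_1(a)}\sigma(s,a)\,ds=0$ for almost every $a$.

The maximality of $t_0$ now gives $t_1=t_0$, which is possible only if $t_0=T$. Hence $\sigma=0$ and $\kappa^n\simeq\kappa$. Lemma 2 gives the convergence of the stresses. ∎

## 3 Analysis

We first fix the notion of solution and the assumptions on the data.

**Definition 2.** A pair $(u,\mathbb S)$ is a *weak solution* of (1), (2) if
$$u\in C_w([0,T];H)\cap L^2(0,T;V)\cap W^{1,4/3}(0,T;V^*),\qquad\mathbb S\in L^2(\Omega_T)^{d\times d},\qquad u(0)=u_0,$$
and the following three conditions hold. First, for all $w\in V$ and almost all $t$,
$$\langle\partial_tu,w\rangle-(u\otimes u,\nabla w)+\nu(\nabla u,\nabla w)+(\mathbb S,\nabla w)=\langle f,w\rangle.\tag{15}$$
Second, (2) holds almost everywhere, with $X$ the DiPerna–Lions flow of $u$. Third, for all $t\in[0,T]$,
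$$\tfrac12\|u(t)\|^2+\int_0^t\int_\Omega\big(\nu|\nabla u|^2+\mathbb S:\nabla u\big)\,dx\,ds\le\tfrac12\|u_0\|^2+\int_0^t\langle f,u\rangle\,ds.\tag{16}$$

A pressure is recovered from (15) by de Rham's lemma [4].

**Assumption 1.** We suppose that $u_0\in H$ and $f\in L^2(0,T;V^*)$. For the three models we require in addition:

- in (A): $\widehat\psi_0\ge0$, $\widehat\psi_0\ln\widehat\psi_0\in L^1_M(\Omega\times D)$, and $\varrho_0:=\int_DM\widehat\psi_0\,dq\in L^\infty(\Omega)$;
- in (B): $\psi_0\ge0$, $\psi_0(a,\cdot)\in L^2(S^{d-1})$ for almost every $a$, and $\varrho_0:=\int\psi_0\,dn\in L^\infty(\Omega)$;
- in (C): the function $c_0(t,a):=\int_t^\infty|m(s)|\,|\mathbb G(F_0(a,s-t))|\,ds$ belongs to $L^2(\Omega_T)$.

The last condition is automatic if $m$ is integrable, or if the fluid was at rest before time zero.

**Theorem 1.** *Let $u_0\in H$ and $f\in L^2(0,T;V^*)$. For every admissible family $(\mathcal T_a)$, the system (1), (2) has a weak solution.*

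**Theorem 2.** *Let Assumption 1 hold. The models (A), (B) and (C) are admissible for every $\nu>0$, and so each of them has a weak solution.*

*In model (A), the density $\widehat\psi(t,X(t,a),q):=y(t,q)$ is nonnegative, and $\int_DM\widehat\psi\,dq\le\|\varrho_0\|_{L^\infty}$. Moreover,*
$$\begin{aligned}\tfrac12\|u(t)\|^2+\beta\mathcal H(t)+(k*\mathcal H)(t)&+\int_0^t\big(\nu\|\nabla u\|^2+\mathcal I\big)\,ds\\&\le\tfrac12\|u_0\|^2+(\beta+|k|_{1,t})\mathcal H(0)+\int_0^t\langle f,u\rangle\,ds,\end{aligned}\tag{17}$$
*where $\mathcal H$ and $\mathcal I$ are the integrals over $\Omega\times D$ of $M(\widehat\psi\ln\widehat\psi-\widehat\psi+1)$ and of $4M\mathbb A\nabla_q\widehat\psi^{1/2}\cdot\nabla_q\widehat\psi^{1/2}$.*

For $k=0$ and $\beta=1$, testing (3) with $\zeta(t,X(t,a),q)$ and changing variables gives the usual Eulerian weak form of the Fokker–Planck equation.

**Theorem 3.** *Let $(\mathcal T_a)$ be admissible with $c\in L^\infty(\Omega)$, and let (L) hold with constants independent of $a$. Suppose that a weak solution $(U,\bar{\mathbb S})$ satisfies $U\in L^2(0,T;W^{2,\infty}(\Omega))$ and $\bar{\mathbb S}\in L^2(0,T;W^{1,\infty}(\Omega))$. Then it is the only weak solution with its data.*

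*Under Assumption 1, these hypotheses on $(\mathcal T_a)$ hold in (A) if $\widehat\psi_0\in L^\infty(\Omega;H_M)$, in (B) if $\gamma=0$, and in (C) if $c_0\in L^\infty(\Omega;L^2(0,T))$.*

The proofs are divided into five steps.

**Step 1 (Regularisation).** We mollify the velocity that carries and deforms the microstructure, in a way that preserves the energy balance.

**Step 2 (Oscillations).** We derive a pointwise energy inequality for the oscillating part of the velocity gradient.

**Step 3 ($n\to\infty$).** We transfer this inequality to particle labels and apply Lemma 4. This proves Theorem 1.

**Step 4 (Models).** We check admissibility of (A), (B) and (C). This proves Theorem 2.

**Step 5 (Uniqueness).** We compare two solutions label by label. This proves Theorem 3.

### 3.1 Step 1: Regularisation and uniform bounds

Let $J_n$ denote convolution in $x$ with an even, smooth probability density supported in the ball of radius $1/n$. For $v\in L^2(0,T;H)$, let $\mathsf C$ be the composition operator of the field $J_nv$, and put
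$$\Sigma_n[v]:=\mathsf C^{-1}\mathcal T(\mathsf C\nabla J_nv)\in L^2(Q).$$
Consider the linear problem for $u$ given by $u(0)=u_0$ and
$$\langle\partial_tu,w\rangle-(u\otimes J_nv,\nabla w)+\nu(\nabla u,\nabla w)+(\Sigma_n[v],\nabla J_nw)_B=\langle f,w\rangle\qquad\forall\,w\in V.\tag{18}$$

**Lemma 5.** *For every $n$, problem (18) has a solution with $u=v=:u^n$. The sequence $(u^n)$ is bounded in $L^\infty(0,T;H)\cap L^2(0,T;V)\cap W^{1,4/3}(0,T;V^*)$, and $\Sigma^n:=\Sigma_n[u^n]$ is bounded in $L^2(Q)$. Let $\mathsf C_n$ be the composition operator of $J_nu^n$, and put $\kappa^n:=\mathsf C_n\nabla J_nu^n$. Then*
$$\tfrac12\|u^n(t)\|^2+\int_B\int_0^t\big(\nu|\kappa^n|^2+\kappa^n:\mathcal T\kappa^n\big)\,ds\,da\le\tfrac12\|u_0\|^2+\int_0^t\langle f,u^n\rangle\,ds.\tag{19}$$

*Proof.* The field $J_nv$ is solenoidal and belongs to $L^2(0,T;L^\infty)$. Hence (18) has a unique solution $u=\Theta(v)$ in $L^2(0,T;V)\cap W^{1,2}(0,T;V^*)$. By (H2) and the Aubin–Lions lemma, $\Theta$ maps bounded subsets of $L^2(0,T;H)$ to relatively compact ones.

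If $v_j\to v$ in this space, then (9) and Lemma 2 give $\Sigma_n[v_j]\rightharpoonup\Sigma_n[v]$ in $L^2(Q)$. Compactness and uniqueness then show that $\Theta$ is continuous.

Suppose that $v=\lambda\Theta(v)$ with $\lambda\in[0,1]$. Then $u=v$ solves (18) with $u_0$, $f$ and $\Sigma_n[v]$ multiplied by $\lambda$. We test with $v$. Since the flow preserves measure, (H3) gives
$$\int_0^t(\Sigma_n[v],\nabla J_nv)_B\,ds\ge-\|c\|^2-\theta\int_0^t\|\nabla v\|^2\,ds .$$
As $\theta<\nu$, this bounds $v$ in $L^\infty(0,T;H)\cap L^2(0,T;V)$, uniformly in $\lambda$ and $n$. Schaefer's theorem gives a fixed point.

The bound on $\Sigma^n$ follows from (H2). The bound on $\partial_tu^n$ follows from the equation and $\|u^n\otimes J_nu^n\|\le\|u^n\|_{L^4}^2$. Finally, (19) follows from the energy identity and $\|\nabla J_nu^n\|\le\|\nabla u^n\|$. ∎

The sequence $(u^n)$ is also bounded in $L^{10/3}(Q)$. Along a subsequence, the Aubin–Lions lemma gives
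$$u^n\to u\ \text{ in }L^3(Q)\cap C([0,T];V^*),\qquad u^n\rightharpoonup u\ \text{ in }L^2(0,T;V),\qquad\Sigma^n\rightharpoonup\mathbb S\ \text{ in }L^2(Q).$$
The limit $(u,\mathbb S)$ has the regularity and the initial value required in Definition 2, and it satisfies (15). It remains to prove (2) and (16).

### 3.2 Step 2: A pointwise energy inequality for oscillations

**Lemma 6.** *Along a subsequence, there are trace-free fields $\Xi^n\rightharpoonup0$ in $L^2(Q)$ such that $(\Xi^n)$ is 2-equi-integrable, $\nabla J_nu^n\simeq\nabla u+\Xi^n$, and*
$$e^n:=\nu|\Xi^n|^2+\Xi^n:\Sigma^n\rightharpoonup e\quad\text{weakly in }L^1(Q),\qquad\text{with }e\le0\text{ almost everywhere}.$$

*Proof.* **Splitting.** Embed the $1$-neighbourhood of $B$ in a flat torus, and extend all fields by zero. For a tensor field $F$, let $w=\mathsf SF$ solve the periodic problem
$$\partial_tw-\nu\Delta w+\nabla\pi=\operatorname{div}F,\qquad\operatorname{div}w=0,\qquad w(0)=0,$$
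with $\pi$ of mean zero. Maximal regularity for the heat equation and boundedness of the Riesz transforms give
$$\|w\|_{L^r(0,T;W^{1,r})}+\|\pi\|_{L^r(0,T;L^r)}\le C_r\|F\|_{L^r(0,T;L^r)},\qquad1<r<\infty.\tag{20}$$

By (E1) we may assume that $\Sigma^n-\mathbb S\simeq G^n$, where $(G^n)$ is 2-equi-integrable. Then $G^n\rightharpoonup0$ in $L^2$. Define
$$F^n:=J_n\Sigma^n-\mathbb S-J_nG^n-u^n\otimes J_nu^n+u\otimes u,$$
$$w^n:=\mathsf S(J_nG^n),\qquad z^n:=\mathsf SF^n,\qquad\Xi^n:=1_\Omega\,J_n\nabla w^n .$$
Since $F^n\to0$ in $L^{3/2}$, we have $z^n\to0$ in $L^{3/2}(0,T;W^{1,3/2})$. Also $w^n\rightharpoonup0$ in $L^2(0,T;W^{1,2})$, and $w^n\to0$ in $L^2$ by the Aubin–Lions lemma.

Uniformly in $n$, the field $G^n$ is the sum of a bounded part and a part that is arbitrarily small in $L^2$. Apply (20) with $r=4$ to the first part and with $r=2$ to the second. This shows that $(\Xi^n)$ is 2-equi-integrable.

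**The remainder.** The field $h^n:=u^n-u-w^n-z^n$ is solenoidal. It tends to zero in $L^{3/2}(\Omega_T)$, and its gradient is bounded in that space. By (18) and (15), its vorticity $\omega^n:=\nabla h^n-(\nabla h^n)^{\mathsf T}$ solves the heat equation in $\Omega_T$.

Interior estimates therefore give $\omega^n\to0$ locally uniformly. Since $\Delta h^n=\operatorname{div}\omega^n$, interior elliptic estimates give $\nabla h^n\to0$ in $L^{3/2}_{\rm loc}(\Omega_T)$. It follows that
$$\nabla J_nu^n-\nabla u-\Xi^n\to0\quad\text{in }L^1_{\rm loc}(\Omega_T).$$
On any compact subset of $B\setminus\overline\Omega$, this expression vanishes for large $n$. It is bounded in $L^2(Q)$, and $\partial\Omega$ is a null set. Hence it tends to zero in $L^1(Q)$.

**Local energy.** Let $0\le\varphi\in C_c^\infty(\Omega_T)$, and test the equation for $w^n$ with $\varphi w^n$. Each term containing a derivative of $\varphi$ is the product of $w^n$ with a field that is bounded in $L^2$, and so it tends to zero. Therefore
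$$\int\varphi\,\big(\nu|\nabla w^n|^2+J_nG^n:\nabla w^n\big)\to0 .$$
We have $|J_n\nabla w^n|^2\le J_n|\nabla w^n|^2$. Moreover, $J_n\varphi\to\varphi$ uniformly, and the commutator of $J_n$ with $\varphi$ has norm $O(1/n)$ on $L^2$. Hence
$$\limsup_{n\to\infty}\int\varphi\,\big(\nu|\Xi^n|^2+G^n:\Xi^n\big)\le0 .$$
By (E2) and $\Xi^n\rightharpoonup0$, we may replace $G^n$ by $\Sigma^n$ here. Again by (E2), the sequence $(e^n)$ is equi-integrable. A subsequence thus has a weak limit $e$, which is nonpositive in $\Omega_T$ and zero elsewhere. ∎

### 3.3 Step 3: The limit process $n\to\infty$

*Proof of Theorem 1.* **The constitutive law.** Let $\mathsf C$ be the composition operator of $u$. Since $J_nu^n\to u$ in $L^1(Q)$, the convergences (9) hold. Put $\kappa:=\mathsf C\nabla u$ and $\xi^n:=\mathsf C_n\Xi^n$.

The flows preserve measure, so $(\xi^n)$ is 2-equi-integrable. By (9) and Lemma 6, $\xi^n\rightharpoonup0$ and $\kappa^n\simeq\kappa+\xi^n$. Since $\mathsf C_n\Sigma^n=\mathcal T\kappa^n$, every measurable $E\subset Q$ satisfies
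$$\int_E\big(\nu|\xi^n|^2+\xi^n:\mathcal T\kappa^n\big)=\int_Q(\mathsf C_n^{-1}1_E)\,e^n\longrightarrow\int_Q(\mathsf C^{-1}1_E)\,e\le0 .$$
The convergence holds because $(e^n)$ is equi-integrable, while the functions $\mathsf C_n^{-1}1_E$ are uniformly bounded and converge in measure.

Lemma 4 now gives $\kappa^n\to\kappa$ and $\mathcal T\kappa^n\to\mathcal T\kappa$ in $L^1(Q)$. Hence $\Sigma^n=\mathsf C_n^{-1}\mathcal T\kappa^n\to\mathsf C^{-1}\mathcal T\kappa$ in $L^1(Q)$. Thus $\mathsf C\mathbb S=\mathcal T\kappa$, which is (2).

**The energy inequality.** Pass to a subsequence such that $|\kappa_a^n-\kappa_a|_1\to0$ for almost every $a$. Fix $t$. For a history $\eta$, (H3) gives
$$W_a(\eta):=\int_0^t\big(\nu|\eta|^2+\eta:\mathcal T_a\eta\big)\,ds\ge(\nu-\theta)|\eta|_{2,t}^2-c(a)^2 .$$
We claim that $\liminf W_a(\kappa_a^n)\ge W_a(\kappa_a)$.

Along any subsequence on which $W_a(\kappa_a^n)$ is bounded, $\zeta^n:=1_{(0,t)}(\kappa_a^n-\kappa_a)$ is bounded in $L^2$ and tends to zero in $L^1$. By (H2) and (H4), both $\zeta^n$ and $\mathcal T_a(\kappa_a+\zeta^n)-\mathcal T_a\kappa_a$ then tend to zero weakly in $L^2$. Using (H1) and (13), we obtain
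$$\begin{aligned}W_a(\kappa_a^n)-W_a(\kappa_a)&=\int_0^t\Big(\nu|\zeta^n|^2+\zeta^n:\big(\mathcal T_a(\kappa_a+\zeta^n)-\mathcal T_a\kappa_a\big)\Big)\,ds+o(1)\\&\ge-\Lambda(a)|\zeta^n|_1^2+o(1).\end{aligned}$$
This proves the claim. Since $W_a\ge-c(a)^2$, Fatou's lemma applies in (19). Together with $u^n(t)\rightharpoonup u(t)$ in $H$, it gives (16). ∎

### 3.4 Step 4: Admissibility of the models

*Proof of Theorem 2 for (A).* We fix a label and write
$$\varrho:=\int_DMy_0\,dq,\qquad h_0:=1+\int_DMy_0\ln_+y_0\,dq .$$
In parts (a)–(c) we suppose that $0\le y_0\in H_M$, so that Lemma 1 defines $y$ and $\mathcal T_a$. Causality follows from uniqueness. Lemma 1(ii), applied to differences, shows that $y$ depends continuously on $(\kappa,y_0)$, which gives measurability.

**(a) Entropy.** Let $\mathcal F(s):=s\ln s-s+1$, and put
$$\mathsf H(y):=\int_DM\mathcal F(y)\,dq,\qquad\mathsf I(y):=4(\mathbb A\nabla_q\sqrt y,\nabla_q\sqrt y)_M .$$
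Test (10) with $\ln(y+\varepsilon)$, use (11), and let $\varepsilon\to0$. The drag term converges to $(\kappa q,\nabla_qy)_M=\kappa:\mathbb S(y)$. We obtain
$$\beta\mathsf H(y(t))+(k*\mathsf H(y))(t)+\int_0^t\mathsf I(y)\,ds\le(\beta+|k|_{1,t})\mathsf H(y_0)+\int_0^t\kappa:\mathbb S(y)\,ds.\tag{21}$$
We have $\mathsf H(y_0)\le h_0$ and $|\mathbb S(y)|^2\le C\|\nabla_qy\|_{L^1_M}^2\le C\varrho\,\mathsf I(y)$. Young's inequality therefore gives
$$\int_0^T\mathsf I(y)\,dt\le C\big(h_0+\varrho|\kappa|_2^2\big),\qquad\|\nabla_qy\|_{L^2(0,T;L^1_M)}^2\le C\varrho\big(h_0+\varrho|\kappa|_2^2\big).\tag{22}$$
Thus (H2) and (H3) hold with $\theta=0$ and $c(a)^2=C(1+\|\varrho_0\|_{L^\infty})h_0(a)$. This function is integrable by Assumption 1.

**(b) A Lipschitz bound that is small with the mass.** Let $y,y'$ be the solutions with histories $\kappa,\kappa'\in\mathcal K_R$ and the same initial value. Put
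$$\xi:=\kappa'-\kappa,\qquad s:=y+y'+2\varepsilon,\qquad r:=(y'-y)/s\in[-1,1].$$
On the positive quadrant, the function $G(y,y'):=sr^2$ is convex with bounded Hessian. Its partial derivatives are $-2r-r^2$ and $2r-r^2$. We test the two equations with these derivatives and add them.

The diffusion terms sum to $2\int_DMs\,\mathbb A\nabla_qr\cdot\nabla_qr\,dq$. The drag terms sum to
$$\int_DM\Big[s(1-r^2)\,\xi q-2\varepsilon\big((1-r)\kappa'-(1+r)\kappa\big)q\Big]\cdot\nabla_qr\,dq .$$
Since $2\varepsilon\le s$ and $\int_DMs\,dq=2\varrho+2\varepsilon$, inequality (11) and Young's inequality give
$$\sup_t\int_DMsr^2\,dq+\int_0^T\!\!\int_DMs|\nabla_qr|^2\,dq\,dt\le C(\varrho+\varepsilon)|\xi|_2^2+C\varepsilon R^2 .$$
From $\nabla_q(y'-y)=s\nabla_qr+r\nabla_qs$ we obtain
$$|\mathbb S(y')-\mathbb S(y)|^2\le C(\varrho+\varepsilon)\int_DMs|\nabla_qr|^2\,dq+C\big(\mathsf I(y)+\mathsf I(y')\big)\int_DMsr^2\,dq .$$
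Integrating in time, using (22) and letting $\varepsilon\to0$, we arrive at
$$|\mathcal T_a\kappa'-\mathcal T_a\kappa|_2^2\le C\varrho\,\big(\varrho+h_0+\varrho R^2\big)\,|\xi|_2^2.\tag{23}$$

**(c) Condition (L) holds uniformly for $y_0$ in bounded subsets of $H_M$.** Suppose not. Then there are $\varepsilon>0$, bounded initial values, and histories $\kappa_n,\kappa_n'\in\mathcal K_R$ whose solutions satisfy
$$|\mathbb S(z_n)|_2>\varepsilon+n|\xi_n|_1,\qquad\text{where}\quad z_n:=\frac{y_n'-y_n}{|\kappa_n'-\kappa_n|_2},\quad\xi_n:=\frac{\kappa_n'-\kappa_n}{|\kappa_n'-\kappa_n|_2}.$$
The function $z_n$ solves (10) with history $\kappa_n'$, zero initial value, and source $\langle g_n,\zeta\rangle=(y_n\,\xi_nq,\nabla_q\zeta)_M$. By Lemma 1, $(z_n)$ is bounded in $\mathcal W$. Consequently $|\xi_n|_1\le C/n$, and $g_n\to0$ in $L^1(0,T;V_M^*)$.

Along a subsequence, $\kappa_n'\rightharpoonup\kappa'$ in $\mathcal K$ and $z_n\rightharpoonup z$ in $\mathcal W$. Since $\mathcal W\hookrightarrow C([0,T];H_M)$, dominated convergence gives
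$$(z_n,\phi)_M\to(z,\phi)_M\quad\text{in }L^2(0,T)\qquad\text{for every }\phi\in H_M .$$
This allows us to pass to the limit in the drag term. Thus $z$ solves (10) with zero data, and $z=0$.

For a vector field $\phi\in C_c^1(D)$ we now have
$$(\nabla_qz_n,\phi)_M=-\big(z_n,M^{-1}\operatorname{div}_q(M\phi)\big)_M\to0\quad\text{in }L^2(0,T).$$
By density, $(\nabla_qz_n,\phi)_M\to0$ in $L^2(0,T)$ for all vector fields $\phi\in L^2_M(D)$. Hence $|\mathbb S(z_n)|_2\to0$, a contradiction.

**(d) Data of finite entropy.** Let $y^j$ and $\mathcal T_a^j$ correspond to the initial value $\min\{y_0,j\}$. For $i>j$, linearity shows that $y^i-y^j$ is a nonnegative solution. Its mass is at most $\varrho_j:=\int_DM(y_0-j)_+\,dq$, which tends to zero, and its value of $h_0$ is at most that of $y_0$.

By conservation of mass and (22), $y^j$ converges in $C([0,T];L^1_M)$ and $\nabla_qy^j$ converges in $L^2(0,T;L^1_M)$. The limit $y$ solves (3) against Lipschitz test functions, and it defines $\mathcal T_a$ through (4). Causality, measurability, (21) and (22) pass to the limit.

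By (23), $\mathcal T_a-\mathcal T_a^j$ is Lipschitz on $\mathcal K_R$ for the $L^2$ norms, with constant $O(\sqrt{\varrho_j})$. Choosing $j$ large and applying (c) to $\mathcal T_a^j$ proves (L).

The family is therefore admissible. The bounds on $\widehat\psi$ follow from nonnegativity and conservation of mass. Integrating (21) over the labels and adding (16) gives (17). ∎

*Proof of Theorem 2 for (B).* Fix a label, and let $\varrho:=\varrho_0(a)$. Add the term $\beta\partial_t\psi$, $0<\beta\le1$, to (5). The proof of Lemma 1 applies on the sphere and gives a nonnegative solution $\psi_\beta$ of mass $\varrho$.

Since $d-1\le2$, Nash's inequality gives $\|\psi_\beta\|_{L^2}^2\le C\varrho\|\psi_\beta\|_{H^1}$. Test the equation with $\psi_\beta$ and integrate the drag term by parts. This yields
$$\int_0^T\|\nabla_n\psi_\beta\|_{L^2}^2\,dt\le C\|\psi_0\|_{L^2}^2+C\varrho\,|\kappa|_2\,\|\psi_\beta\|_{L^2(0,T;H^1)} .$$
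Thus $(\psi_\beta)$ is bounded in $L^2(0,T;H^1)$. A weak limit as $\beta\to0$ is a nonnegative solution $\psi$ of (5) with mass $\varrho$. The function $k*[\psi-\psi_0]$ belongs to $W^{1,2}(0,T;H^{-3})$ and vanishes at $t=0$.

Let $\psi,\psi'$ be such solutions for $\kappa,\kappa'\in\mathcal K_R$. Put $z:=\psi'-\psi$ and $\xi:=\kappa'-\kappa$. In $Z:=H^{-3}(S^{d-1})$, the standard commutator estimate and the embedding $H^3\hookrightarrow C^1$ give
$$|(\operatorname{div}_n(b_{\kappa'}z),z)_Z|\le C|\kappa'(t)|\,\|z\|_Z^2,\qquad\|\operatorname{div}_n(b_\xi\psi)\|_Z\le C\varrho\,|\xi(t)| .$$
Inequality (12) therefore gives
$$\|z\|_Z^2\le C\,\tilde k*\big(|\kappa'|\,\|z\|_Z^2+\varrho\,|\xi|\,\|z\|_Z\big).$$
The quantity $Y:=\operatorname{ess\,sup}_te^{-\lambda t}\|z(t)\|_Z$ is finite by the mass bound, and it satisfies
$$Y^2\le CR\,|e^{-2\lambda t}\tilde k|_2\,Y^2+C\varrho\,Y\,\big\|\tilde k*|\xi|\big\|_{L^\infty}.$$
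Choose $\lambda$ large, and approximate $\tilde k$ in $L^2$ by bounded functions. For every $\varepsilon>0$ we obtain
$$\|z\|_{L^\infty(0,T;Z)}\le\varepsilon|\xi|_2+C(R,\varepsilon,\|\varrho_0\|_{L^\infty})\,|\xi|_1.\tag{24}$$
In particular the solution is unique, and $\mathcal T_a$ is causal and measurable.

By (6), $|\mathcal T_a\kappa|\le C\varrho(1+|\kappa|)$ and $\kappa:\mathcal T_a\kappa\ge-C\varrho|\kappa|$ pointwise in time. These bounds give (H2) and (H3). Finally,
$$\mathcal T_a\kappa'-\mathcal T_a\kappa=\gamma\int(\xi:n\otimes n)\,n\otimes n\,\psi'\,dn+O\big((1+|\kappa(t)|)\,\|z\|_Z\big).$$
The first term is bounded by $C|\xi(t)|$ and has a nonnegative product with $\xi$. Hence (24) gives (H4) and (H5). If $\gamma=0$, it also gives (L) uniformly in $a$. ∎

*Proof of Theorem 2 for (C).* Causality and measurability are clear. For $0<\delta\le\infty$ put $g_\delta(t):=1_{t<\delta}\int_t^\delta|m(s)|\,ds$. By (7), $g_\infty\in L^1(0,T)$, and $|g_\delta|_1\le\int_0^\delta s|m(s)|\,ds\to0$ as $\delta\to0$.

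Integrating (8) along the history gives
$$|\mathbb G(F_s(t))|\le C\int_{(t-s)_+}^t|\kappa|\,dt'+1_{s>t}\,|\mathbb G(F_0(a,s-t))| .$$
We use this bound for $s<\delta$, and the boundedness of $\mathbb G$ for $s\ge\delta$. This gives
$$|\mathcal T_a\kappa|\le C\,g_\delta*|\kappa|+c_0(\cdot,a)+C_\delta$$
pointwise in time. For small $\delta$, (H2) and (H3) follow with $c(a)=C(1+|c_0(\cdot,a)|_2)$.

Next let $\kappa$ and $\kappa+\xi$ lie in $\mathcal K_R$, and consider the histories $\kappa+\lambda\xi$ with $0\le\lambda\le1$. Duhamel's formula gives $\partial_\lambda F_s(t)=A\,F_s(t)$, where
$$A=\int_{(t-s)_+}^t\Phi(t,t')\,\xi(t')\,\Phi(t,t')^{-1}\,dt' .$$
This matrix is trace-free, and $|A|\le C_R\int_{(t-s)_+}^t|\xi|\,dt'$. By (8) and Fubini's theorem,
$$|\mathcal T_a(\kappa+\xi)-\mathcal T_a\kappa|\le C_R\,g_\infty*|\xi|$$
pointwise in time. Approximating $g_\infty$ in $L^1$ by bounded functions gives (L), uniformly in $a$. ∎

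**Remark 1.** For a model given by an ordinary differential equation, the verification is shorter still. Take the Giesekus law $\dot{\mathbb B}=\kappa\mathbb B+\mathbb B\kappa^{\mathsf T}-\mathbb B^2+\mathbb B$, with $\mathcal T_a\kappa=\mathbb B$ and $0\le\mathbb B_0\in L^1(\Omega)$. The trace of the equation gives (H2) and (H3), and Gronwall's lemma gives (L).

**Remark 2.** The memory term in (3) can be made frame-indifferent. Let $\kappa^{s}$ and $\kappa^{w}$ be the symmetric and skew parts of $\kappa$, and let $\dot O=\kappa^{w}O$ with $O(0)=\mathbb I$. Define
$$\mathcal T^\circ_a\kappa:=O\,[\mathcal T_a(O^{\mathsf T}\kappa^{s}O)]^{s}\,O^{\mathsf T}.$$
If $\mathcal T_a$ satisfies (H1)–(H3) and (L), then so does $\mathcal T_a^\circ$, because $\|O'-O\|_{L^\infty}\le C|\kappa'-\kappa|_1$. Theorem 1 therefore also covers the corresponding objective model.

### 3.5 Step 5: Uniqueness

*Proof of Theorem 3.* The statements about the three models were established in Step 4. Let $(u,\mathbb S)$ be any weak solution with the same data as $(U,\bar{\mathbb S})$, and put $v:=u-U$.

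The field $U$ belongs to $L^2(0,T;L^\infty)$, and $u$ satisfies (16). We apply Serrin's argument [23], treating the divergences of the two stresses as forces in $L^2(0,T;V^*)$. This gives
$$\tfrac12\|v(t)\|^2+\int_0^t\!\!\int_\Omega\big(\nu|\nabla v|^2+\nabla v:(\mathbb S-\bar{\mathbb S})\big)\,dx\,ds\le\int_0^t\|\nabla U\|_{L^\infty}\|v\|^2\,ds.\tag{25}$$

Let $X$ and $Y$ be the flows of $u$ and $U$, and put $N(t):=\int_0^t\|v\|^2\,ds$. Since $U$ is Lipschitz in space, Gronwall's lemma gives
$$\int_\Omega\sup_{s\le t}|X(s,a)-Y(s,a)|^2\,da\le CN(t).$$
Define $\kappa:=\nabla U\circ Y$, $\xi:=\nabla u\circ X-\kappa$ and $Z(t):=\int_\Omega|\xi(\cdot,a)|_{2,t}^2\,da$. By (2) and the regularity of $U$ and $\bar{\mathbb S}$,
$$\nabla v\circ X=\xi+e_1,\qquad(\mathbb S-\bar{\mathbb S})\circ X=\mathcal T(\kappa+\xi)-\mathcal T\kappa+e_2,$$
where $\|e_i\|_{L^2((0,t)\times\Omega)}^2\le CN(t)$ for $i=1,2$.

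The histories $\kappa_a$ are bounded in $\mathcal K$ uniformly in $a$. Hence the proof of Lemma 3 gives (13) with a constant $\Lambda$. Moreover, $|\mathcal T_a(\kappa_a+\xi)-\mathcal T_a\kappa_a|_{2,t}\le C|\xi|_{2,t}$. This follows from (L) when $|\xi|_{2,t}\le1$, and from (H2) otherwise.

After the change of variables $x=X(s,a)$, the space-time integral on the left of (25) is therefore at least
$$\tfrac12(\nu-\theta')Z(t)-\Lambda\int_\Omega|\xi(\cdot,a)|_{1,t}^2\,da-CN(t).$$
For any $h>0$, splitting the time interval at $(t-h)_+$ gives
$$|\xi|_{1,t}^2\le2h\,|\xi|_{2,t}^2+\frac{2T}{h}\int_0^t|\xi|_{2,s}^2\,ds .$$
Choosing $h$ small, we deduce from (25) that
$$\|v(t)\|^2+Z(t)\le C\int_0^t\big(1+\|\nabla U\|_{L^\infty}\big)\big(\|v\|^2+Z\big)\,ds .$$
Gronwall's lemma gives $v=0$. The flows then coincide, and (2) gives $\mathbb S=\bar{\mathbb S}$. ∎

## 4 Outlook

Theorem 1 reduces large-data existence for a viscoelastic fluid with a Newtonian solvent to estimates for one particle in a prescribed homogeneous flow. The constitutive law need not be a differential equation, and no compactness in space has to be built into the model. This is why kinetic, integral and rate-type laws can be treated by the same argument.

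Three limitations remain.

1. For springs we need $\beta>0$, although it may be arbitrarily small. When $\beta=0$, estimate (11) gives no bound that is uniform in time, and we have not been able to verify (H5). The purely fractional operator is covered only for rods, with $\tilde k\in L^2$.
2. Memory recorded at a fixed point in space, as in [13, 14], couples different particles. Removing centre-of-mass diffusion from those systems requires another idea.
3. Hypothesis (H2) excludes Hookean springs and the Oldroyd-B model, for which the energy gives no square-integrable bound on the stress [8].

It would also be of interest to know whether a sufficiently singular memory kernel can replace the solvent viscosity.
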